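\documentclass[12pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\GL}{\mathbf{GL}}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Brk}{Brk}
\DeclareMathOperator{\init}{in}

\title[Sharp bounds for ideal invariants]{Sharp bounds for ideal invariants \\ and for Stillman's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

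\begin{abstract}
Erman, Sam and Snowden showed that a large class of ideal invariants can be bounded in terms of the number $r$ and the degree $d$ of the generators. We give an explicit form of their theorem which, for $d\ge 3$, is optimal up to adding an absolute constant to $r$. In particular, over any field, the best bound in Stillman's conjecture lies between $2\uparrow^{d-1}(r-12)$ and $2\uparrow^{d-1}(r+4)$. For quadrics it is exponential in $r$, and is $2^{r+O(\log r)}$ in positive characteristic. This disproves a conjecture of Ananyan and Hochster in every degree $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

Stillman's conjecture, proved by Ananyan and Hochster \cite{AH1}, bounds the projective dimension of an ideal without reference to the number of variables. Erman, Sam and Snowden \cite{ESS} extended this to all ideal invariants satisfying two mild conditions. Their proof rests on Draisma's noetherianity theorem \cite{Dr} and produces no bound. In this paper we give an explicit bound and show that it cannot be substantially lowered. It has the size of the Ackermann function.

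\subsection{Ideal invariants}

Let $\bk$ be a field and put $A_n=\bk[x_1,\dots,x_n]$. When discussing general invariants we take $\bk$ algebraically closed. Following \cite{ESS}, an {\bf ideal invariant} $\nu$ assigns an element of $\mathbf{Z}\cup\{\infty\}$ to each homogeneous ideal $I\subset A_n$, unchanged by linear changes of coordinates. It is {\bf cone-stable} if $\nu(IA_{n+1})=\nu(I)$. It is {\bf weakly upper semi-continuous} if the loci $\nu\ge k$ are closed in every family of homogeneous ideals, over a variety, whose quotient is flat. We say that $I$ has {\bf size $(d,r)$} if it is generated by at most $r$ forms of positive degree at most $d$. The main theorem of \cite{ESS} says that a cone-stable weakly upper semi-continuous invariant has a bound, depending on $d$ and $r$, for its finite values on ideals of size $(d,r)$.

We write $U_k(x)=2\uparrow^k x$ for Knuth's arrow function:
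\[
U_1(x)=2^x, \qquad U_{k+1}(0)=1, \qquad U_{k+1}(x+1)=U_k(U_{k+1}(x)).
\]
Thus $U_2(x)$ is a tower of $2$'s of height $x$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $r\ge1$.
\begin{enumerate}
\item[(a)] Put $N=2\uparrow^{d-1}(r+6)$. For every ideal $I$ of size $(d,r)$, in any number of variables, there is a monomial ideal $J\subset A_N$, generated in degrees at most $N$, such that $\nu(I)\le\nu(J)$ for every cone-stable weakly upper semi-continuous invariant $\nu$.
\item[(b)] If $r\ge12$ and $N<2\uparrow^{d-1}(r-12)$, then {\rm (a)} fails, even if $J$ may be any homogeneous ideal of $A_N$.
\end{enumerate}
\end{theorem}

A finite-valued $\nu$ is therefore bounded by its maximum on an explicit finite list of monomial ideals, and the list does not depend on $\nu$. If $\nu$ takes the value $\infty$ then (a) still holds, but it need not bound the finite values of $\nu$. In \S\ref{ss:infinite} we show that no list independent of $\nu$ can bound them, and we give the version of (a) that contains the full theorem of \cite{ESS}.

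\subsection{The Stillman number}

The {\bf Stillman number} $P(d,r)=P_{\bk}(d,r)$ is the supremum of $\pd(A_n/I)$ over all $n$ and all ideals $I\subset A_n$ of size $(d,r)$. It is the least number of variables in which every invariant as above attains its supremum (Proposition~\ref{prop:restrict}). Theorem~\ref{thm:main} thus comes down to estimating $P$.

\begin{theorem}\label{thm:P}
For every field and all $d\ge3$ and $r\ge12$, we have
\[
2\uparrow^{d-1}(r-12)\ \le\ P(d,r)\ \le\ 2\uparrow^{d-1}(r+4).
\]
The upper bound holds for all $r\ge1$.
\end{theorem}

For quadrics, Ananyan and Hochster proved that $P(2,r)\le 2^{r+1}(r-2)+4$ when $r\ge2$ \cite[Theorem~1.11]{AH2}. We show that exponential growth really occurs.

\begin{theorem}\label{thm:quadrics}
\begin{enumerate}
\item[(a)] Over every field, $P(2,10n+6)\ge3\cdot2^n$ for all $n\ge0$.
\item[(b)] In characteristic $p>0$, we have $P(2,r)\ge c_p\,2^r/r^{20}$ for a constant $c_p>0$. Hence $\log_2P(2,r)=r+O_p(\log r)$.
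\end{enumerate}
\end{theorem}

So the best bound for quadrics that is valid over all fields is $2^{r+O(\log r)}$. In characteristic $0$ we determine $\log P(2,r)$ only up to a constant factor; see Question~\ref{q:char0}.

\begin{theorem}\label{thm:three}
For every field and all $d\ge17$, we have $2\uparrow^{d-15}3\le P(d,3)\le2\uparrow^{d+1}3$. In particular, no primitive recursive function of $d$ bounds the projective dimension of ideals generated by three forms of degree $d$.
\end{theorem}

Ananyan and Hochster conjectured that $P(d,r)\le C_dr^d$, and that $r$ quadrics generating an ideal of height $h$ give projective dimension at most $h(r-h+1)$ \cite[Conjecture~11.4]{AH2}. The second statement was first raised as a question in \cite{HMMS}; see \cite{GMM} for recent progress on it. The first statement is false for every $d\ge2$ by Theorem~\ref{thm:quadrics}(a). The second fails for $r=106$, since $3\cdot2^{10}>107^2/4$.

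\begin{remark}
The lower bounds previously known to us are polynomial in $r$ for fixed $d$ \cite{Mc1,BMN}, and of the form $d^{cd}$ for three generators \cite{Mc2}. The best general upper bound was
\[
P(d,r)\le(d+1)\uparrow^{d^2+d-2}\big((d+1)\uparrow r\big) \qquad (r\ge2),
\]
due to Caviglia, Liang and Meng \cite[Theorem~A]{CLM}. Theorem~\ref{thm:P} lowers the number of arrows to $d-1$ and shows that this number is correct. For cubics, an upper bound of tower type is indicated in \cite[Discussion~6.6]{AH2}. The preprint \cite{CL}, an earlier version of \cite{CLM}, announced towers whose height depends only on $d$. That claim is incompatible with Theorem~\ref{thm:P}, and \cite{CLM} does not make it.
\end{remark}

\subsection{The methods}

The lower bounds start from the ring
\[
\bk[x_1,\dots,x_N,z]/(x_1^2,\dots,x_N^2,\ x_1g_1(z)+\dots+x_Ng_N(z)),
\]
whose piece of degree $N$ in $x$ is $\bk[z]/(g_1,\dots,g_N)$. One equation thus imposes $N$ equations of lower degree on a direct summand. This device appears in McCullough's examples \cite{Mc1}, and a two-variable form of it appears in \cite{CCMPV,Mc2}. Our observation is that the summand can play the role of $\bk[x]/(x_1^2,\dots,x_N^2)$ in a second step, at the price of only one more equation. This gives Ackermann's recursion. A matrix version of the device handles quadrics.

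The upper bound follows the strategy of \cite{AH1}: forms that are too singular are repeatedly rewritten in terms of forms of lower degree. We combine this with the linear estimate of Kazhdan, Lampert and Polishchuk \cite{KLP}, and with a new criterion for regular sequences. The criterion removes the dependence on $r$ from the first rewriting step, which is needed to obtain an absolute constant in Theorem~\ref{thm:P}.

\subsection{Outline}

The lower bounds are proved in \S\ref{s:lower} and the upper bound in \S\ref{s:upper}; the two sections can be read separately. We deduce Theorem~\ref{thm:main} in \S\ref{s:invariants}. In \S\ref{s:comments} we treat regularity and infinite values, and state what remains open.

We use without comment that $U_k(x)$ is increasing in $x$, that $U_k(x)\ge2^x\ge2x$, that $U_{k+1}(3)=U_k(4)$, and that $U_k(x+1)\ge2^{U_k(x)}$ for $k\ge2$.

\section{Ideals with large projective dimension}\label{s:lower}

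\subsection{Setup}

In this section $\bk$ is any field, and ideals need not be homogeneous. Let $I$ be an ideal in a polynomial ring $S$, let $x$ be a subset of the variables, and let $E$ be a $\bk[x]$-module. We say that $I$ {\bf carries} $E$ if $E$ is isomorphic to a direct summand of $S/I$ as a $\bk[x]$-module. This notion has two formal properties.
\begin{enumerate}
\item[(C1)] If $I$ carries $E$, and $E'$ is a direct summand of $E$ over $\bk[x']$ for some $x'\subset x$, then $I$ carries $E'$.
\item[(C2)] Suppose $I$ carries $E$, let $z$ be a set of new variables, and let $F_1,\dots,F_b\in\bk[x,z]$. Then $IS[z]+(F_1,\dots,F_b)$ carries the $\bk[x,z]$-module $E[z]/(F_1,\dots,F_b)E[z]$.
\end{enumerate}
The second holds because $E\mapsto E[z]/(F_1,\dots,F_b)E[z]$ is an additive functor on $\bk[x]$-modules.

\begin{lemma}\label{lem:pd}
Suppose an ideal generated by $r$ polynomials of degree at most $d$ carries a $\bk[x_1,\dots,x_N]$-module having a non-zero element killed by $x_1,\dots,x_N$. Then $P(d,r)\ge N$.
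\end{lemma}

\begin{proof}
Let the ideal be $I=(f_1,\dots,f_r)\subset S=\bk[x_1,\dots,x_n]$. Let $I'\subset S[h]$ be generated by the degree $d$ forms $h^df_i(x/h)$. The automorphism $x_i\mapsto hx_i$ of $S[h^{\pm1}]$ takes the extension of $I'$ to that of $I$, and preserves the ideal $(x_1,\dots,x_N)$. So a localization of $S[h]/I'$ has a non-zero element killed by $x_1,\dots,x_N$. Hence $S[h]/I'$ has an associated prime of height at least $N$. Projective dimension is at least the height of any associated prime.
\end{proof}

\subsection{Imposing many equations at once}

Put $D_m=\bk[x_1,\dots,x_m]/(x_1,\dots,x_m)^2$. We regard $D_m^{\otimes N}$ as a module over the polynomial ring in variables $x_{\beta,j}$, with $1\le\beta\le N$ and $1\le j\le m$. It has a non-zero element killed by all $mN$ variables.

\begin{lemma}\label{lem:parallel}
Suppose $I$ carries $D_m^{\otimes N}$. Let $z$ be a set of new variables, and let $\phi_1,\dots,\phi_N$ be $m\times b$ matrices over $\bk[z]$. Put
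\[
F_a=\sum_{\beta=1}^N\sum_{j=1}^m x_{\beta,j}\,(\phi_\beta)_{j,a} \qquad (1\le a\le b).
\]
Then $I+(F_1,\dots,F_b)$ carries $\coker(\phi_1)\otimes_{\bk[z]}\cdots\otimes_{\bk[z]}\coker(\phi_N)$.
\end{lemma}

\begin{proof}
Let $E=D_m^{\otimes N}$, and grade $E[z]$ by degree in the $x$ variables. Each $F_a$ has degree $1$, so $E[z]/(F_1,\dots,F_b)E[z]$ is graded, and its pieces are direct summands over $\bk[z]$. Let $V_\beta$ be the free $\bk[z]$-module on $x_{\beta,1},\dots,x_{\beta,m}$. Then, with tensor products over $\bk[z]$,
\[
E[z]_N=\bigotimes_\beta V_\beta, \qquad E[z]_{N-1}=\bigoplus_\beta\ \bigotimes_{\alpha\ne\beta}V_\alpha .
\]
The variables $x_{\alpha,j}$ with $\alpha\ne\beta$ kill the $\beta$th summand of $E[z]_{N-1}$. So $F_a$ acts on this summand by inserting the $a$th column of $\phi_\beta$ in position $\beta$. The degree $N$ piece of the quotient is therefore the tensor product of the cokernels. Now apply (C2) and (C1).
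\end{proof}

\begin{corollary}\label{cor:parallel}
Let $z$ be a set of new variables.
\begin{enumerate}
\item[(a)] Suppose $I$ carries $D_1^{\otimes N}$, and $J\subset\bk[z]$ is generated by $bN$ polynomials of degree at most $e$. Then adding $b$ generators of degree at most $e+1$ to $I$ gives an ideal carrying $\bk[z]/J$.
\item[(b)] Suppose $I$ carries $D_3^{\otimes N}$. For $1\le\beta\le N$, let $\epsilon_\beta$ and $\epsilon'_\beta$ be among the variables $z$, and let $J_\beta\subset\bk[z]$ be generated by $c$ polynomials of the form $\ell_0+\epsilon_\beta\ell_1+\epsilon'_\beta\ell_2$ with $\deg\ell_i\le1$. Then adding $c+2$ generators of degree at most $2$ to $I$ gives an ideal carrying $\bk[z]/(J_1+\dots+J_N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), divide the generators of $J$ into $N$ matrices of size $1\times b$. For (b), the module $\bk[z]/J_\beta$ has a presentation with generators $e_0,e_1,e_2$ and relations
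\[
e_1-\epsilon_\beta e_0, \qquad e_2-\epsilon'_\beta e_0, \qquad \ell_0e_0+\ell_1e_1+\ell_2e_2,
\]
with one relation of the last kind for each generator of $J_\beta$. It is thus the cokernel of a $3\times(c+2)$ matrix with entries of degree at most $1$.
\end{proof}

\subsection{Quadrics}

Ten quadrics suffice to double the number of copies of $D_3$.

\begin{proposition}\label{prop:double}
For each $n\ge0$, some ideal generated by $10n+6$ polynomials of degree at most $2$ carries $D_3^{\otimes2^n}$.
\end{proposition}

\begin{proof}
For $n=0$ take $(x_1,x_2,x_3)^2$. For the inductive step, consider
\[
B=\bk[\epsilon,w_1,w_2,w_3,y_1,y_2,y_3]/(\epsilon^2,\ y_1-\epsilon w_1,\ y_2-\epsilon w_2,\ y_3-\epsilon w_3)\cong\bk[\epsilon,w_1,w_2,w_3]/(\epsilon^2).
\]
Grade $B$ by $\deg\epsilon=-1$, $\deg w_j=1$ and $\deg y_j=0$. The degree $0$ piece has basis $1,\epsilon w_1,\epsilon w_2,\epsilon w_3$. It is a direct summand of $B$ over $\bk[y_1,y_2,y_3]$, and is isomorphic to $D_3$.

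The ring $B\otimes_\bk B$ is defined by eight equations of the form allowed in Corollary~\ref{cor:parallel}(b). Suppose $I$ carries $D_3^{\otimes N}$. Apply the corollary to $N$ copies of these equations, in disjoint sets of variables. Ten more generators give an ideal carrying $B^{\otimes2N}$, and hence $D_3^{\otimes2N}$ by (C1).
\end{proof}

Theorem~\ref{thm:quadrics}(a) follows from Proposition~\ref{prop:double} and Lemma~\ref{lem:pd}.

\subsection{Higher degrees}

Let $\Lambda(d,r)$ be the largest $N$ such that some ideal generated by at most $r$ polynomials of degree at most $d$ carries $D_1^{\otimes N}=\bk[x_1,\dots,x_N]/(x_1^2,\dots,x_N^2)$. This function is non-decreasing in $d$ and $r$, and $\Lambda(d,r)\le P(d,r)$ by Lemma~\ref{lem:pd}.

\begin{lemma}\label{lem:recursion}
We have:
\begin{enumerate}
\item[(a)] $\Lambda(2,10n+6)\ge2^n$ for $n\ge0$;
\item[(b)] $\Lambda(3,12)\ge81$;
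\item[(c)] $\Lambda(d+1,r+1)\ge\Lambda(d,\Lambda(d+1,r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The module $D_1$ is a direct summand of $D_3$ over $\bk[x_1]$. Apply Proposition~\ref{prop:double}.

(b) Corollary~\ref{cor:parallel}(a), with $J=(z_1^2,\dots,z_{3N}^2)$, gives $\Lambda(3,r+3)\ge3\Lambda(3,r)$. Also $\Lambda(3,3)\ge3$.

(c) Put $N=\Lambda(d+1,r)$. Apply Corollary~\ref{cor:parallel}(a) with $b=1$, taking for $J$ an ideal that realizes $\Lambda(d,N)$. Then use (C1).
\end{proof}

\begin{proposition}\label{prop:lower}
For $d\ge3$ and $r\ge12$, we have $\Lambda(d,r)\ge U_{d-1}(r-12)$.
\end{proposition}

\begin{proof}
Put $\theta(x)=20x+56$, and let $(H_d)$ be the statement
\[
\Lambda(d,\theta(x))\ge\theta(U_{d-1}(x)) \quad\text{for all integers } x\ge1.
\]
Lemma~\ref{lem:recursion}(a) gives $\Lambda(2,\theta(x))\ge2^{2x+5}\ge\theta(2^x)$, so $(H_2)$ holds. Assume $(H_d)$ for some $d\ge2$. We show by induction on $j\ge0$ that
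\begin{equation}\label{eq:lower}
\Lambda(d+1,12+j)\ge\theta(U_d(j)).
\end{equation}
For $j=0$ this follows from Lemma~\ref{lem:recursion}(b), as $\theta(1)=76$. Given \eqref{eq:lower} for $j$, Lemma~\ref{lem:recursion}(c) and $(H_d)$ give
\[
\Lambda(d+1,13+j)\ge\Lambda\big(d,\theta(U_d(j))\big)\ge\theta\big(U_{d-1}(U_d(j))\big)=\theta(U_d(j+1)).
\]
This proves \eqref{eq:lower}, which implies $(H_{d+1})$ because $\theta(x)\ge12+x$. Thus \eqref{eq:lower} holds for all $d\ge2$.
\end{proof}

This proves the lower bound in Theorem~\ref{thm:P}. We pass to three generators as in \cite[Proposition~2.1]{Mc2}.

\begin{corollary}\label{cor:three}
For $d\ge17$, we have $\Lambda(d,3)\ge U_{d-15}(3)$.
\end{corollary}

\begin{proof}
Let $g_0,\dots,g_{14}\in\bk[z]$ realize $\Lambda(d-14,15)$, which is at least $U_{d-15}(3)$. In the quotient of $\bk[x,y,z]$ by $(x^{15},y^{15},\sum_ix^iy^{14-i}g_i)$, the piece of degree $28$ in $x,y$ is $\bk[z]/(g_0,\dots,g_{14})$. Apply (C1).
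\end{proof}

\subsection{Quadrics in positive characteristic}

Suppose $\bk$ has characteristic $p>0$. We now arrange for almost every quadric to double the number of variables. For $k\ge1$, put
\[
q_k=\sum_{i=1}^{2^{k-1}}x_i\,x_{2^{k-1}+i}, \qquad J_k=\big(x_1^{p^k},\ q_1^{p^{k-1}},\ q_2^{p^{k-2}},\ \dots,\ q_k\big)\subset A_{2^k}.
\]
Let $J_0=(x_1)\subset A_1$. Then $J_k$ is generated by $q_k$ and the Frobenius power $J_{k-1}^{[p]}$.

\begin{lemma}\label{lem:frob}
There is $s_k\in A_{2^k}$ with $(J_k:s_k)=(x_1,\dots,x_{2^k})$.
\end{lemma}

\begin{proof}
Take $s_0=1$. Let $k\ge1$, and put $N=2^{k-1}$ and $K=J_{k-1}^{[p]}\subset A_N$. Frobenius is flat on a polynomial ring, so $(K:s_{k-1}^p)=(x_1^p,\dots,x_N^p)$. Put $s_k=s_{k-1}^p(x_1\cdots x_N)^{p-1}$ and $u_i=s_k/x_i$ for $i\le N$. Then $s_k\notin K$, while $x_is_k\in K$ for $i\le N$, and $x_ju_i\in K$ for distinct $i,j\le N$. It follows that $u_iq_k\equiv x_{N+i}s_k$ modulo $KA_{2N}$. So every variable multiplies $s_k$ into $J_k$. Setting $x_{N+1},\dots,x_{2N}$ equal to $0$ maps $J_k$ onto $K$, so $s_k\notin J_k$.
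\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadrics}(b)]
Fix $L\ge1$, and let
\[
C=\bk[x_1,t_1,\dots,t_L]/(x_1^{p^L},\ t_1^{p^{L-1}},\ \dots,\ t_L).
\]
By repeated squaring, an $a$th power can be computed with at most $2\log_2a$ multiplications. Introduce a variable for the result of each multiplication. This presents $C$ by at most $(L+1)(2L\log_2p+1)$ equations, each of which is a variable or has the form $z''-zz'$. Choose $n\le2\log_2L+O_p(1)$ such that $2^n$ is at least the number of equations. By Proposition~\ref{prop:double} and Corollary~\ref{cor:parallel}(b) with $c=1$, some ideal generated by $10n+9$ polynomials of degree at most $2$ carries $C$.

Now adjoin variables $x_2,\dots,x_{2^L}$ and the $L$ generators $t_k-q_k$. By (C2) and (C1), the resulting ideal carries $A_{2^L}/J_L$. Lemmas~\ref{lem:frob} and~\ref{lem:pd} give $P(2,L+10n+9)\ge2^L$. For large $r$ we may therefore take $L=r-20\log_2r-O_p(1)$, and small $r$ are absorbed by the constant $c_p$. The last assertion of the theorem follows from the upper bound in \cite{AH2}.
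\end{proof}

\section{Small subalgebras}\label{s:upper}

\subsection{Notation}

In this section $\bk$ is algebraically closed, $S$ is a polynomial ring over $\bk$, and all forms have positive degree. Fix $d\ge3$. For a polynomial $F$, let $\partial F$ denote the list of its partial derivatives. The {\bf Birch rank} $\Brk(F)$ of a non-zero form is the height of the ideal $(\partial F)$; it is $\infty$ when $F$ is linear.

If $G$ is a regular sequence of forms, then $\bk[G]$ is a polynomial ring over which $S$ is free. An ideal generated by elements of $\bk[G]$ therefore has $\pd(S/I)\le|G|$. So our aim is to place given forms in such a subalgebra.

\subsection{Singular forms}

When the characteristic does not divide $\deg F$, the following lemma is contained in \cite{KLP}, which builds on work of Schmidt \cite{Sc}. We give a proof that works in every characteristic.

\begin{lemma}\label{lem:collapse}
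Let $F$ be a non-zero form of degree $e$, with $2\le e\le d$. Then $F$ lies in a subalgebra generated by at most $2d(\Brk(F)+1)$ forms of degree less than $e$.
\end{lemma}

\begin{proof}
The cone $V(F,\partial F)$ has an irreducible component $Z$ of codimension $c\le\Brk(F)+1$. Give $Z$ the reduced structure and choose a smooth point $a\in Z$. In the local ring at $a$, the ideal of $Z$ is generated by functions $u_1,\dots,u_c$ whose differentials at $a$ are independent. Write $F=\sum_ju_jv_j$ in this ring. The differential of $F$ vanishes at $a$, so $v_j(a)=0$ for all $j$.

Expand $u_j(a+x)$ and $v_j(a+x)$ as power series in $x$, with homogeneous components $u_{j,i}$ and $v_{j,i}$. Neither series has a constant term. The degree $e$ component of $F(a+x)$ is $F(x)$, and so
\[
F=\sum_{j=1}^c\sum_{i=1}^{e-1}u_{j,i}\,v_{j,e-i}. \qedhere
\]
\end{proof}

The next lemma refines the Jacobian argument of \cite[Theorem~2.1]{AH1} by recording where the singular form occurs in the sequence.

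\begin{lemma}\label{lem:jacobian}
Let $h_1,\dots,h_q$ be linearly independent forms, listed in non-decreasing order of degree, which are not a regular sequence. Then there are $j\le q$ and a form $F$ of degree at least $2$, lying in the span of $h_1,\dots,h_j$ but not in that of $h_1,\dots,h_{j-1}$, such that
\[
\hgt(h_1,\dots,h_q,\partial F)\le q+j-2.
\]
\end{lemma}

\begin{proof}
Let $Z$ be a component of $V(h_1,\dots,h_q)$ of codimension at most $q-1$. At a smooth point of $Z$, the gradients $\nabla h_i$ lie in the conormal space and so are dependent. They are therefore dependent on all of $Z$. Let $j$ be minimal such that $\nabla h_1,\dots,\nabla h_j$ are dependent at every point of $Z$.

On a dense open subset of $Z$, the first $j-1$ gradients are independent and there is a unique relation $\nabla h_j+\sum_{i<j}c_i\nabla h_i=0$. The coefficients $c_i$ define a morphism to $\bA^{j-1}$, which has a non-empty fiber of dimension at least $\dim Z-(j-1)$. Use the corresponding constants to form the polynomial $b=h_j+\sum_{i<j}c_ih_i$. Then $\mathfrak a=(h_1,\dots,h_q,\partial b)$ is a proper ideal of height at most $q+j-2$. In particular, $b$ is not linear.

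Let $F$ be the top degree component of $b$. It involves $h_j$ because of the way the $h_i$ are ordered. Each partial derivative of $F$ is either zero or the top degree component of the corresponding derivative of $b$. So $(h_1,\dots,h_q,\partial F)$ is contained in the ideal of top degree components of $\mathfrak a$, which has the same height as $\mathfrak a$.
\end{proof}

\subsection{Regularization}

Let $t\ge1$. We call a list $G$ of linearly independent forms {\bf $t$-strong} if every non-zero form in its span has Birch rank at least $2(|G|+t)$. Put $\mu=5d$, and define increasing functions on the positive integers by
\[
R_1(x)=\mu x, \qquad R_e(x)=R_{e-1}^{\circ x}(x),
\]
where ${}^{\circ x}$ denotes the $x$-fold iterate. The next proof is the descent from \cite[Theorem~B]{AH1}, with the steps counted.

\begin{lemma}\label{lem:regularize}
Let $e\le d$ and $t\ge1$. Any $n$ forms of degree at most $e$ lie in $\bk[G]$ for some $t$-strong list $G$ of forms of degree at most $e$ with $\mu(|G|+t)\le R_e(n+t)$.
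\end{lemma}

\begin{proof}
For $e=1$, take a basis of the span. For $e>1$ we proceed in rounds. Suppose a round starts with a list $H$, and put $M=|H|+t$. Replace the degree $e$ members of $H$ by a basis of their span, of size $n_e$ say. Apply the inductive hypothesis to the other members, with $t+n_e$ in place of $t$. Together these give a list $G$ such that $H\subset\bk[G]$ and $M'=|G|+t$ satisfies $\mu M'\le R_{e-1}(M)$. All non-zero forms of degree less than $e$ in the span of $G$ have Birch rank at least $2M'$.

If $G$ is $t$-strong, we stop. Otherwise its span contains a non-zero form $F$ of degree $e$ with $\Brk(F)<2M'$. After a change of basis $F$ is a member of $G$, and by Lemma~\ref{lem:collapse} we can replace it by at most $4dM'$ forms of lower degree. The new list $H'$ has fewer members of degree $e$ than $H$, and $|H'|+t\le\mu M'\le R_{e-1}(M)$. We start the next round with $H'$. There are at most $n+1\le n+t$ rounds, which gives the stated bound.
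\end{proof}

\subsection{The subalgebra theorem}

Define integers $M_i$ and $b_i$ by $M_0=1$, $b_0=0$, and
\[
M_i=R_{d-1}(9dM_{i-1}^2), \qquad b_i=8dM_{i-1}^2 \qquad (i\ge1).
\]
The $M_i$ are strictly increasing, so $M_{i-1}\ge i$. By Lemma~\ref{lem:regularize}, we have:
\begin{enumerate}
\item[$(*)$] Any $b_i$ or fewer forms of degree less than $d$ lie in $\bk[G]$, for some $1$-strong list $G$ of forms of degree less than $d$ with $|G|<M_i$.
\end{enumerate}

\begin{proposition}\label{prop:small}
Any $r$ forms of degree $d$ lie in a subalgebra generated by a regular sequence of at most $M_r$ forms.
\end{proposition}

\begin{proof}
We may assume that the span $W$ of the forms has dimension $r$. Choose a basis $f_1,\dots,f_r$ of $W$ in which $f_k$ has the least Birch rank among the elements of $W$ outside the span of $f_1,\dots,f_{k-1}$. The numbers $\sigma_k=\Brk(f_k)$ are non-decreasing. Let $m$ be the largest index with $\sigma_m<4M_{m-1}$, or $m=0$ if there is none. Thus $\sigma_k\ge4M_{k-1}$ for all $k>m$.

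\begin{claim}
Let $m\le i\le r$.
\begin{enumerate}
\item[(a)] If $G$ is a $1$-strong list of forms of degree less than $d$ with $|G|<M_i$, then $G,f_{i+1},\dots,f_r$ is a regular sequence.
\item[(b)] If $g_1,\dots,g_c$ is a regular sequence of forms of degree less than $d$ with $c\le b_i$, then $g_1,\dots,g_c,f_{i+1},\dots,f_r$ is a regular sequence.
\end{enumerate}
\end{claim}

For each $i$, (a) implies (b). Indeed, choose $G$ as in $(*)$ with $g_1,\dots,g_c\in\bk[G]$. By (a), $S$ is free over $\bk[G]$ and over the polynomial ring $\bk[G][f_{i+1},\dots,f_r]$. The first fact shows that $g_1,\dots,g_c$ is regular in $\bk[G]$, and the second then gives (b).

We prove (a) by descending induction on $i$. Put $n=|G|$, and suppose that (a) fails. Apply Lemma~\ref{lem:jacobian}, with $q=n+r-i$, to obtain $j$ and $F$. Put $k=i+\max(0,j-n)$, so that $i\le k\le r$ and $j\le n+k-i$. The ideal $\mathfrak a=(G,f_{i+1},\dots,f_r,\partial F)$ satisfies
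\begin{equation}\label{eq:height}
\hgt\mathfrak a\le q+j-2\le2n+r+k-2i-2.
\end{equation}
Put $c=2n+2(k-i)$. We check that $\Brk(F)\ge c$. If $k=i$, then $F$ is in the span of $G$, and so $\Brk(F)\ge2n+2$. If $k>i$, then $F$ lies in $W$ and involves $f_k$, and so
\[
\Brk(F)\ge\sigma_k\ge4M_{k-1}\ge2M_i+2k\ge c.
\]
Hence $c$ general linear combinations $g_1,\dots,g_c$ of the partial derivatives of $F$ form a regular sequence. They have degree less than $d$, and $c\le4M_k\le b_{k+1}$.

If $k<r$, then (b) for $k+1$ shows that $g_1,\dots,g_c,f_{k+2},\dots,f_r$ is a regular sequence in $\mathfrak a$. If $k=r$, then $\hgt\mathfrak a\ge c$. In either case,
\[
\hgt\mathfrak a\ge c+r-k-1=2n+r+k-2i-1,
\]
which contradicts \eqref{eq:height}. This proves the claim.

If $m\ge1$, then by Lemma~\ref{lem:collapse} the forms $f_1,\dots,f_m$ lie in a subalgebra generated by at most $m\cdot2d\cdot4M_{m-1}\le b_m$ forms of degree less than $d$. Choose $G$ for these forms as in $(*)$, taking $G$ empty if $m=0$. Then $W\subset\bk[G,f_{m+1},\dots,f_r]$. The generators of this algebra form a regular sequence by the claim, and their number is at most $M_m+r-m\le M_r$.
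\end{proof}

\subsection{Estimates}

It remains to compare $M_r$ with the arrow functions.

\begin{lemma}\label{lem:estimate}
We have $100d^2M_r^2\le U_{d-1}(r+4)$ for all $r\ge0$.
\end{lemma}

\begin{proof}
We first show that $\mu R_e(x)\le U_{e-1}(\mu x)$ for $e\ge2$ and $x\ge1$. Since $\mu\ge15$, we have
\[
\mu R_2(x)=\mu^{x+1}x\le(2\mu^2)^x\le2^{\mu x}.
\]
If the inequality holds for $e$, then
\[
\mu R_{e+1}(x)\le U_{e-1}^{\circ x}(\mu x)\le U_{e-1}^{\circ x}\big(U_e((\mu-1)x)\big)=U_e(\mu x).
\]

Next, $4U_k(y)^2\le U_k(2y+2)$ for $k\ge1$ and $y\ge3$. For $k=1$ this is an equality. For $k\ge2$, put $u=U_k(y)\ge8$ and note that $4u^2\le2^u\le U_k(y+1)$.

Now let $T_i=100d^2M_i^2=4(\mu M_i)^2$ and $y=45d^2M_{i-1}^2$. Then $\mu M_i\le U_{d-2}(y)$ and $2y+2\le T_{i-1}$, so $T_i\le U_{d-2}(T_{i-1})$. It therefore suffices to show that $T_0=100d^2\le U_{d-1}(4)$. For $d=3$ this says $900\le65536$. When $d$ increases by one, the left side at most doubles, while the right side at least doubles because $U_d(4)=U_{d-1}(U_{d-1}(4))$.
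\end{proof}

\subsection{Proof of Theorems~\ref{thm:P} and~\ref{thm:three}}

Let $I\subset S$ have size $(d,r)$. Projective dimension is unchanged by field extension, so we may assume $\bk$ is algebraically closed. Multiply each generator by a power of a new variable $h$ so that it has degree exactly $d$. Inverting $h$ shows that this does not decrease the projective dimension. Proposition~\ref{prop:small} now gives $P(d,r)\le M_r$, and Lemma~\ref{lem:estimate} gives
\begin{equation}\label{eq:upper}
10d\cdot P(d,r)\le U_{d-1}(r+4).
\end{equation}
Together with Proposition~\ref{prop:lower}, this proves Theorem~\ref{thm:P}. Theorem~\ref{thm:three} follows from Corollary~\ref{cor:three} and the inequalities
\[
P(d,3)\le U_{d-1}(7)\le U_{d-1}(U_d(3))=U_d(4)=U_{d+1}(3).
\]
Its last assertion holds because the Ackermann-type function $k\mapsto U_k(3)$ eventually exceeds every primitive recursive function. \hfill\qedsymbol

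\begin{remark}
The bounds of Theorem~\ref{thm:P} also hold, over an algebraically closed field, for the least $B$ such that any $r$ forms of degree $d$ lie in a subalgebra generated by a regular sequence of at most $B$ forms. Indeed, the argument above shows that $P(d,r)\le B\le M_r$.
\end{remark}

\section{Theorems about ideal invariants}\label{s:invariants}

\subsection{Linear sections}

From now on $\bk$ is algebraically closed. The following argument is the one underlying generic initial ideals; compare \cite{BS} and \cite[\S3.3]{ESS}.

\begin{proposition}\label{prop:restrict}
Let $I\subset A_n$ have size $(d,r)$, and let $P(d,r)\le m\le n$. After a general change of coordinates, let $I'\subset A_m$ be obtained from $I$ by setting $x_{m+1},\dots,x_n$ equal to $0$. Then $I'A_n$ and $I$ have the same Hilbert function, and $\nu(I)\le\nu(I')$ for every cone-stable weakly upper semi-continuous invariant $\nu$.
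\end{proposition}

\begin{proof}
By the Auslander--Buchsbaum formula, $A_n/I$ has depth at least $n-m$. So in general coordinates $x_{m+1},\dots,x_n$ is a regular sequence on $A_n/I$. This gives the statement about Hilbert functions.

Let $f_1,\dots,f_r$ be homogeneous generators of $I$, and let $\mathcal I\subset A_n[t]$ be generated by the polynomials $f_i(x_1,\dots,x_m,tx_{m+1},\dots,tx_n)$. Specializing $t$ to a non-zero value gives an ideal isomorphic to $I$, and specializing it to $0$ gives $I'A_n$. Each graded piece of $A_n[t]/\mathcal I$ is thus a finitely generated $\bk[t]$-module whose closed fibers all have the same dimension, and so is free. For each integer $k\le\nu(I)$, the closed locus $\nu\ge k$ contains $\bA^1\setminus\{0\}$, and therefore contains $0$. Hence $\nu(I)\le\nu(I'A_n)=\nu(I')$.
\end{proof}

The invariant $I\mapsto\pd(A_n/I)$ is cone-stable and weakly upper semi-continuous, and it is at most $m$ on ideals of $A_m$. So the hypothesis $m\ge P(d,r)$ cannot be weakened. The proposition also applies when $d=2$, in which case Theorem~\ref{thm:quadrics} estimates the number of variables required.

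\subsection{Proof of Theorem~\ref{thm:main}}

Put $P=P(d,r)$, and let $I\subset A_n$ have size $(d,r)$. By cone-stability we may assume $n\ge P$. Let $I'\subset A_P$ be given by Proposition~\ref{prop:restrict}, and let $\init(I')$ be its initial ideal for some monomial order. There is a flat family over $\bA^1$ with fiber $\init(I')$ at $0$ and with all other fibers isomorphic to $I'$ \cite[\S15.8]{Ei}. Thus $\nu(I)\le\nu(I')\le\nu(\init(I'))$.

Dub\'e \cite{Du} proved that an ideal in $P$ variables generated in degrees at most $d$ has a Gr\"obner basis in degrees at most $2(d^2/2+d)^{2^{P-1}}$, over any field and for any monomial order. By \eqref{eq:upper}, we have $P+d\le U_{d-1}(r+4)$, and so
\[
2(d^2/2+d)^{2^{P-1}}\le2^{1+d2^P}\le2^{2^{P+d}}\le U_{d-1}(r+6)=N.
\]
Since $P\le N$ as well, the ideal $J=\init(I')A_N$ satisfies (a). For (b), take $\nu$ to be projective dimension and apply Theorem~\ref{thm:P}. \hfill\qedsymbol

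\section{Additional comments}\label{s:comments}

\subsection{Regularity}

Let $Q(d,r)$ be the largest Castelnuovo--Mumford regularity of an ideal of size $(d,r)$. McCullough \cite{Mc2} showed that $Q(d,3)$ is at least doubly exponential in $d$. Caviglia's comparison between regularity and projective dimension (see \cite{MS}) lets us transfer our bounds to $Q$. We include the short argument.

\begin{proposition}
For $d\ge3$ and $r\ge17$, we have $U_{d-1}(r-15)\le Q(d,r)\le U_{d-1}(r+7)$.
\end{proposition}

\begin{proof}
Regularity is cone-stable and weakly upper semi-continuous. By the Taylor resolution, the ideal $J$ in Theorem~\ref{thm:main}(a) has regularity at most $N^2\le2^N\le U_{d-1}(r+7)$.

For the lower bound, let $I$ have size $(d,r)$ and put $Q=Q(d,r)$. In general coordinates, the reverse lexicographic initial ideal $\init(I)$ is generated in degrees at most $Q$ \cite{BS}. Let $\gamma_j$ be the number of its minimal generators of degree at most $j$, plus the number of given generators of $I$ of degree greater than $j$. Then $\gamma_0\le r$, and Buchberger's algorithm gives $\gamma_{j+1}\le\gamma_j+\binom{\gamma_j}{2}\le\gamma_j^2$. So $\init(I)$ has at most $r^{2^Q}$ generators, and the Taylor resolution gives $P(d,r)\le r^{2^Q}$.

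Put $u=U_{d-1}(r-15)$, so that $u\ge4$ and $\log_2r\le2^u$. If $Q\le u$, then
\[
P(d,r)\le2^{2^{2u}}<2^{2^{2^u}}\le U_{d-1}(r-12),
\]
which contradicts Theorem~\ref{thm:P}.
\end{proof}

\subsection{Invariants with infinite values}\label{ss:infinite}

When $\nu$ can be infinite, the number of variables needed to see its largest finite value is not bounded in terms of $d$ and $r$.

\begin{example}
Fix $a\ge1$. Let $\rho(I)$ be the least number of linear forms needed to write some non-zero quadric in $I$, or $\infty$ if $I$ contains no such quadric. Let $\nu(I)$ be $\infty$, $1$ or $0$ according as $\rho(I)\le a$, $\rho(I)=a+1$ or $\rho(I)>a+1$. This invariant is cone-stable. It is weakly upper semi-continuous because the quadrics in a flat family form a vector bundle, whose projectivization is proper over the base. It takes the value $1$ on some ideal generated by one quadric, but on no ideal in $a$ or fewer variables.
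\end{example}

The only obstruction is the locus where $\nu$ is infinite.

\begin{proposition}\label{prop:infinite}
Let $\nu$ be cone-stable and weakly upper semi-continuous, and fix $d$ and $r$. There is an integer $m_0$, which depends only on the set of ideals of size $(d,r)$ where $\nu=\infty$ and is $0$ if this set is empty, with the following property. For every $I$ of size $(d,r)$ with $\nu(I)<\infty$, there is an ideal $I'$ of size $(d,r)$ in $m=\max(m_0,P(d,r))$ variables with $\nu(I)\le\nu(I')<\infty$.
\end{proposition}

\begin{proof}
It suffices to treat generators of fixed degrees $d_1,\dots,d_r$. Let $X$ be the space of such tuples of forms in $\bk[x_1,x_2,\dots]$, and let $\GL=\bigcup_n\GL_n$. We use two results from \cite[\S\S2--3]{ESS}. First, the Hilbert numerator divides $X$ into finitely many strata $X^\lambda$, and the locus $\nu=\infty$ is Zariski closed in each stratum. Second, by Draisma's theorem, every $\GL$-stable closed subset of $X$ is cut out by the translates of finitely many polynomials in the coefficients of the forms.

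Let $W^\lambda\subset X$ be the closure of the locus in $X^\lambda$ where $\nu=\infty$, and choose such polynomials for each $W^\lambda$. Choose $m_0$ so that they involve only coefficients of monomials in $x_1,\dots,x_{m_0}$. Suppose $I$ is given by a point of $X^\lambda$ and $\nu(I)<\infty$. This point is not in $W^\lambda$. So after adjoining enough variables and making a general change of coordinates, one of the polynomials chosen for $W^\lambda$ is non-zero on it. That polynomial remains non-zero on the restriction $I'$ to the first $m$ variables. By Proposition~\ref{prop:restrict}, $I'$ lies in $X^\lambda$ and $\nu(I)\le\nu(I')$. Since $I'$ is not in $W^\lambda$, we have $\nu(I')<\infty$.
\end{proof}

In a fixed number of variables, the finite values of $\nu$ are bounded by ordinary noetherianity, applied to a flattening stratification. So Proposition~\ref{prop:infinite} contains \cite[Theorem~1.1]{ESS}, and Draisma's theorem is needed only to produce $m_0$.

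\subsection{Quadrics in characteristic zero}

Lemma~\ref{lem:frob} uses the Frobenius map, and we do not have a substitute for it. In characteristic $0$, Theorem~\ref{thm:quadrics}(a) and \cite{AH2} show only that the exponential growth rate of $P(2,r)$ lies between $2^{1/10}$ and $2$.

\begin{question}\label{q:char0}
Is $P_{\bk}(2,r)=2^{r+o(r)}$ when $\bk$ has characteristic $0$?
\end{question}

\end{document}
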